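\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}

\begin{document}
\title[Prescribed polynomial hulls]{A short proof of the Arosio--Wold theorem on prescribed polynomial hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short and elementary proof of the theorem of Arosio and Wold on totally real embeddings with prescribed polynomial hulls. The step that controls the hull does not use total reality. As a result, it also shows that every compact smooth manifold of dimension $d$ has a smooth polynomially convex embedding into $\C^{d+1}$.
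\end{abstract}

\maketitle

\section{Introduction}

The purpose of this note is to give a simple proof of the theorem below. Throughout, smooth means $C^\infty$, manifolds have positive dimension and may have boundary, and $\widehat K$ is the polynomial hull of a compact set $K$.

\begin{theorem}[Arosio--Wold {\cite[Theorem 1.1]{AW}}]\label{main}
Suppose that $d>1$, that $K$ is a compact subset of a smooth totally real $d$-dimensional submanifold $X\subset\C^m$, and that $\phi\colon X\to M$ is a smooth embedding into a compact smooth $d$-dimensional manifold. Put $n=\max\{m,\lfloor \frac{3d}{2}\rfloor\}$ and identify $\C^m$ with $\C^m\times\{0\}\subset\C^n$. Then some smooth totally real embedding $\psi\colon M\to\C^n$ satisfies
\begin{itemize}
\item[(i)] $\psi(\phi(z))=z$ for all $z\in K$,
\item[(ii)] $\widehat{\psi(M)}=\psi(M)\cup\widehat K$.
\end{itemize}
\end{theorem}

Arosio and Wold used it to obtain the next statement, which Izzo and Stout \cite{IS} had proved for surfaces.

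\begin{corollary}[{\cite[Corollary 1.3]{AW}}]\label{cor}
Every compact smooth manifold of dimension $d>1$ is diffeomorphic to a totally real submanifold $\Sigma\subset\C^{\lfloor 3d/2\rfloor}$ for which $\widehat\Sigma\setminus\Sigma$ is a nonempty set containing no analytic disc.
\end{corollary}

The difficulty in Theorem \ref{main} lies in a perturbation result, \cite[Theorem 1.4]{AW}. We prove it in a stronger form, in which the map need not be totally real, or even an embedding.

\begin{theorem}\label{nohull}
Let $M$ be a compact smooth manifold of dimension $d<n$, let $K\subset\C^n$ be compact and polynomially convex (possibly empty), and let $f\colon M\to\C^n$ be a smooth map. Give the space
$$\cF=\{g\in C^\infty(M,\C^n): g=f \text{ on } f^{-1}(K)\}$$
the $C^\infty$ topology. Then the maps $g$ for which $K\cup g(M)$ is polynomially convex form a residual, and hence dense, subset of $\cF$.
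\end{theorem}

Totally real embeddings form a $C^1$-open set, so this contains \cite[Theorem 1.4]{AW}. Earlier results for totally real embeddings and $K=\varnothing$ are due to Forstneri\v c and Rosay \cite{FR}, Forstneri\v c \cite{F}, and L\o w and Wold \cite{LW}. The later refinements in \cite{ASW2,GS} take the results of \cite{AW} as input.

The proof in \cite{AW}, which follows \cite{LW}, pushes small disjoint cubes of $M$ into complex hypersurfaces in general position by means of automorphisms of $\C^n$, and then applies Jensen measures. The grid between the cubes requires an induction on the dimension, and each stage relies on localization and stability theorems for hulls near totally real sets.

We keep the idea of pushing cubes into subvarieties one at a time, but we first fix a ball $B$ and ask only that the hull miss $B$. An explicit formula moves a cube into an algebraic set \emph{disjoint from $B$}, and such a cube cannot bring a point of $B$ into the hull. Since missing $B$ is an open condition, later perturbations may move the cube off its algebraic set without harm. The cubes can therefore overlap, and none of the tools listed in the previous paragraph is needed. Baire's theorem then takes care of all balls at once.

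The explicit formula (Lemma \ref{cube}) adds a rapidly growing term parallel to a separating hyperplane. This device is familiar from the construction of proper holomorphic maps that avoid convex sets; see Forstneri\v c and Ritter \cite{FRi} and Drinovec Drnov\v sek and Forstneri\v c \cite{DF}. For an earlier Baire category theorem on polynomially convex embeddings, in the continuous setting, see Katz \cite{Katz}.

By Whitney's theorem, embeddings are open and dense in $C^\infty(M,\C^{d+1})$. Thus the case $K=\varnothing$ of Theorem \ref{nohull} has the following by-product.

\begin{corollary}\label{optimal}
Every compact smooth manifold of dimension $d$ embeds smoothly into $\C^{d+1}$ with polynomially convex image.
\end{corollary}

For closed manifolds the dimension $d+1$ is optimal \cite[Corollary 2.3.5]{Stout}, so this answers \cite[Question 4]{IS}. The analogue for topological embeddings is due to Vodovoz and Zaidenberg \cite{VZ}. In the smooth case, Arosio, Samuelsson Kalm and Wold \cite{ASW1} obtained $d+1$ for $d\le 11$ and $\lfloor 5d/4\rfloor-1$ for $d\geq 12$, and Gupta and Shafikov \cite{GS} independently obtained $\lfloor 5d/4\rfloor$. Those papers also prove polynomial approximation of continuous functions on the image, which we do not address.

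\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

Here we take Theorem \ref{nohull} for granted and deduce the two results along the lines of \cite{AW}. We call a smooth map $f\colon M\to\C^n$ \emph{totally real at} $x$ if $df_x$ takes a basis of $T_xM$ to vectors that are linearly independent over $\C$. For compact $M$, a totally real embedding is the same as an injective smooth map that is totally real at every point. The first lemma is a relative form of the standard general position result \cite[Lemma 5.3]{FR}.

\begin{lemma}\label{position}
Let $M$ be a compact smooth manifold of dimension $d>1$, let $A\subset M$ be closed, and let $n\geq\lfloor\frac{3d}{2}\rfloor$. Suppose that $f_0\colon M\to\C^n$ is smooth, injective on $A$, and totally real at each point of $A$. Then there is a smooth totally real embedding $f\colon M\to\C^n$ with $f=f_0$ on $A$. It can be chosen to omit any given point $p\notin f_0(A)$.
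\end{lemma}

\begin{proof}
Take an embedding $\iota\colon M\to\R^N$ and a smooth real function $\chi$ whose zero set is $A$, and put $h=\chi^2\cdot(1,\iota)\colon M\to\R^{N+1}$. Both $h$ and $dh$ vanish on $A$, while on $M\setminus A$ the map $h$ is an injective immersion without zeros. For a complex $n\times(N+1)$ matrix $\Lambda$, let $f_\Lambda=f_0+\Lambda h$. This map agrees with $f_0$ to first order on $A$, so it has the required properties unless one of the following happens at some $x\in M\setminus A$.
\begin{enumerate}
\item $f_\Lambda(x)=f_\Lambda(y)$ for some $y\neq x$. Since $h(x)\neq h(y)$, the affine map $\Lambda\mapsto f_\Lambda(x)-f_\Lambda(y)$ is onto $\C^n$. The condition has real codimension $2n>2d$.
\item $f_\Lambda(x)=p$. Since $h(x)\neq0$, this has real codimension $2n>d$.
\item In local coordinates, the complex $n\times d$ matrix $df_\Lambda(x)$ has rank $r<d$. Since $dh_x$ is injective, the affine map $\Lambda\mapsto df_\Lambda(x)$ is onto the space of all complex $n\times d$ matrices. Those of rank $r$ form a submanifold of real codimension $2(n-r)(d-r)\geq 2(n-d+1)>d$.
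\end{enumerate}
In each case the codimension exceeds the dimension of the set of pairs $(x,y)$ or points $x$ in question. By the parametric transversality theorem \cite[Chapter 3, Theorem 2.7]{Hirsch}, applied with the interior and the boundary of $M$ treated separately, none of these happens for generic $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A=\phi(K)$. Using a partition of unity, choose a smooth map $f_0\colon M\to\C^n$ equal to $\phi^{-1}$ on a neighborhood of $A$ in $\phi(X)$. It is injective on $A$, and it is totally real at each point of $A$ because $X$ is totally real and $\dim X=\dim M$. Let $f$ be the embedding given by Lemma \ref{position}.

As $n>d$, Theorem \ref{nohull} applies to $f$ and $\widehat K$. It gives a map $\psi$, so close to $f$ that it is a totally real embedding, such that $\psi=f$ on $f^{-1}(\widehat K)\supset A$ and $\psi(M)\cup\widehat K$ is polynomially convex. The first property gives (i), whence $K\subset\psi(M)$ and $\psi(M)\cup\widehat K\subset\widehat{\psi(M)}$. The second gives the opposite inclusion.
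\end{proof}

Note that $f$, and therefore $\psi$, can be made to omit any given point $p\notin K$.

\begin{proof}[Proof of Corollary \ref{cor}]
Alexander \cite{Alexander} showed that each neighborhood of the diagonal in the unit torus $\bT^2\subset\C^2$ contains a compact set $K$ such that $\widehat K\setminus K$ is nonempty and contains no analytic disc (see also \cite[Theorem 2.2]{AW}). Take such a $K$ in the annulus $W=\{z\in\bT^2:z_1\neq-z_2\}$, and fix $p\in\widehat K\setminus K$. The totally real manifold $X=W\times\R^{d-2}\subset\C^d$ is diffeomorphic to $S^1\times\R^{d-1}$, so it embeds into $\R^d$ and hence into the given manifold $M$. Apply Theorem \ref{main} with $\psi$ omitting $p$. Then $\Sigma=\psi(M)$ satisfies $p\in\widehat\Sigma\setminus\Sigma\subset\widehat K\setminus K$.
\end{proof}

\section{Proof of the main lemma}

The main lemma removes one ball from the hull.

\begin{lemma}\label{oneball}
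In the setting of Theorem \ref{nohull}, let $g_0\in\cF$ and let $B$ be a closed ball disjoint from $K\cup g_0(M)$. Then every neighborhood of $g_0$ in $\cF$ contains a nonempty open set of maps $g$ for which the hull of $K\cup g(M)$ misses $B$.
\end{lemma}

We need two well-known remarks on hulls and one approximation lemma.

\begin{lemma}\label{hulls}
Let $L$, $Y$ and $B$ be compact subsets of $\C^n$.
\begin{enumerate}
\item If $\widehat L$ misses $B$, then $L$ has a neighborhood $U$ such that the hull of every compact subset of $U$ misses $B$.
\item If $Y$ lies in an algebraic set $V$, then $\widehat{L\cup Y}\subset\widehat L\cup V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness of $B$ there are finitely many polynomials $u_i$ with $\max_i|u_i|<1$ on $L$ and $\max_i|u_i|>1$ on $B$. Take $U=\{\max_i|u_i|<1\}$.

(2) Given $p\notin\widehat L\cup V$, choose polynomials $u,v$ with $u(p)=v(p)=1$, $|u|<1$ on $L$, and $v=0$ on $V$. For large $k$, the polynomial $u^kv$ has modulus less than $1$ on $L\cup Y$ and equals $1$ at $p$.
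\end{proof}

Write $I=[-1,1]$. We call two compact subsets of $\C^n$ \emph{separated} if they lie in opposite open half-spaces of some real affine hyperplane.

\begin{lemma}\label{cube}
Let $d<n$, let $g\colon I^d\to\C^n$ be smooth, and let $B$ be a compact set separated from $g(I^d)$. Then $g$ is a limit in $C^\infty(I^d,\C^n)$ of polynomial maps $F\colon\C^d\to\C^n$ whose images $F(\C^d)$ are algebraic sets disjoint from $B$.
\end{lemma}

\begin{proof}
By the Weierstrass theorem with derivatives, we may assume that $g$ is the restriction of a polynomial map $P\colon\C^d\to\C^n$ of degree at most $D$. Choose complex affine coordinates $w$ on $\C^n$ such that $\re w_n>0$ on $P(I^d)$ and $\re w_n<0$ on $B$. We use the maximum norm on $\C^d$ and $\C^n$.

For $z\in\C^d$, write $z_j=\frac12(\zeta_j+\zeta_j^{-1})$ with $|\zeta_j|\geq1$, and set $r=r(z)=\max_j|\zeta_j|$. For $t>1$ the sets $\{r\leq t\}$ are products of filled ellipses. They are compact neighborhoods of $I^d$ that shrink to $I^d$ as $t\to1$. We can thus fix $\rho>1$ with
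\begin{equation}\label{side}
\re P_n>0\quad\text{on }\{r\leq\rho^2\}.
\end{equation}
Since $|z|\leq r$, we also have $|P|\leq Cr^D$ on $\C^d$ for some constant $C$.

Let $T_N$ be the Chebyshev polynomial of degree $N$, so that $T_N(z_j)=\frac12(\zeta_j^N+\zeta_j^{-N})$, and define
$$F_N(z)=P(z)+\rho^{-N}\bigl(T_N(z_1),\dots,T_N(z_d),0,\dots,0\bigr).$$
Then
\begin{equation}\label{growth}
\tfrac12(r/\rho)^N-\tfrac12\;\leq\;|F_N-P|\;\leq\;(r/\rho)^N\quad\text{on }\C^d.
\end{equation}
By the upper bound, $F_N\to P$ uniformly on $\{r\leq\sqrt\rho\}$. The Cauchy estimates give convergence in $C^\infty(I^d,\C^n)$.

Next, $F_N$ omits $B$ when $N$ is large. If $r\leq\rho^2$, this follows from \eqref{side}, because $d<n$ and so the last component of $F_N$ is $P_n$. If $r>\rho^2$, then $r/\rho>\sqrt r$, and \eqref{growth} gives
$$|F_N|\geq\tfrac12r^{N/2}-\tfrac12-Cr^D.$$
For large $N$ the right-hand side exceeds $\max_B|w|$ for all $r>\rho^2$ simultaneously.

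Finally, if $N>D$ and $j\leq d$, the $j$-th component of $F_N$ is a nonzero multiple of $z_j^N$ plus terms of lower total degree. By induction on the degree, the monomials with all exponents less than $N$ generate $\C[z]$ as a module over the algebra generated by the components of $F_N$. In other words $F_N$ is a finite morphism, and the image of a finite morphism is an algebraic set \cite[Chapter 1, \S5.3]{Sh}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{oneball}]
Let $A=f^{-1}(K)$, and let $\cU$ be an open neighborhood of $g_0$ in $\cF$. For a compact set $S\subset M$ put
$$\cG(S)=\{g\in\cF:\text{the hull of }K\cup g(S)\text{ misses }B\}.$$
This set is open by Lemma \ref{hulls}(1), so it suffices to show that $\cU\cap\cG(M)\neq\varnothing$.

Since $g_0(A)\subset K$ and $\widehat K=K$ misses $B$, Lemma \ref{hulls}(1) also gives a compact neighborhood $S_0$ of $A$ with $g_0\in\cG(S_0)$. Since $B$ is convex and misses $g_0(M)$, each point of $M\setminus A$ has a neighborhood in $M\setminus A$ that is a closed coordinate cube whose image under $g_0$ is separated from $B$. (At a boundary point, the cube has a face on $\partial M$.) By compactness there are finitely many such cubes $I_1,\dots,I_s$, and compact sets $Q_j$ in the interior of $I_j$ relative to $M$, such that
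$$M=S_0\cup Q_1\cup\dots\cup Q_s.$$
Shrink $\cU$ around $g_0$ so that $g(I_j)$ is separated from $B$ for all $j$ and all $g\in\cU$.

Put $S_j=S_{j-1}\cup Q_j$. We show by induction that $\cU\cap\cG(S_j)\neq\varnothing$. For $j=0$ this set contains $g_0$. Suppose that $g\in\cU\cap\cG(S_{j-1})$. Identify $I_j$ with $I^d$, and choose a smooth function $\chi$ on $M$ that equals $1$ on $Q_j$ and is supported in the interior of $I_j$ relative to $M$. Let $F$ be a polynomial map given by Lemma \ref{cube} for $g|_{I_j}$, and set
$$\tilde g=g+\chi\cdot(F-g).$$
Then $\tilde g\in\cF$, because $I_j$ misses $A$. If $F$ is close enough to $g$ in $C^\infty(I_j,\C^n)$, then $\tilde g$ still lies in the open set $\cU\cap\cG(S_{j-1})$. Moreover $\tilde g(Q_j)$ lies in the algebraic set $F(\C^d)$. Applying Lemma \ref{hulls}(2) with $L=K\cup\tilde g(S_{j-1})$ and $Y=\tilde g(Q_j)$, we find that the hull of $K\cup\tilde g(S_j)$ is contained in $\widehat L\cup F(\C^d)$. Neither of these two sets meets $B$, so $\tilde g\in\cU\cap\cG(S_j)$. The case $j=s$ proves the lemma.
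\end{proof}

\section{Proof of Theorem \ref{nohull}}

For a closed ball $B\subset\C^n$, let $\cE_B$ be the set of $g\in\cF$ such that $B$ misses $K\cup g(M)$ but meets its hull. By Lemma \ref{oneball}, every open set that meets $\cE_B$ has a nonempty open subset disjoint from $\cE_B$. Hence $\cE_B$ is nowhere dense.

If $K\cup g(M)$ is not polynomially convex, then $g\in\cE_B$ for some ball $B$ with rational center and radius. Such maps $g$ therefore form a meager subset of $\cF$. As a closed affine subspace of the Fr\'echet space $C^\infty(M,\C^n)$, the space $\cF$ is completely metrizable, and Baire's theorem finishes the proof. \qed

\end{document}
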